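\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\tate}[1]{\langle #1\rangle}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\rk}{\operatorname{rank}}

\title{Higher homotopy groups for overconvergent isocrystals}
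\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the homotopy exact sequence of Lazda and P\'al to a long exact sequence of higher homotopy groups, for overconvergent isocrystals with or without Frobenius structures. We then prove that every smooth affine variety in characteristic $p$ is a $K(\pi,1)$ for isocrystals with Frobenius structures, so that its rigid cohomology is the cohomology of its Tannakian fundamental group. The main step is a Bertini theorem on affine space, which we prove using $p$-adic differential equations. Finally, we identify the component group of the overconvergent fundamental group with the \'etale fundamental group, without any properness hypothesis.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A fibration of topological spaces has a long exact sequence of homotopy groups. One would like the same to hold for a smooth and proper family of varieties, whichever kind of local system is used to build the groups. In characteristic $p$ the $p$-adic local systems are the overconvergent isocrystals. They form a Tannakian category, with dual group $\pi_1^\dagger(X)$, and Lazda and P\'al \cite{LP17} proved that
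\[ \pi_1^\dagger(X_s)\rightarrow \pi_1^\dagger(X)\rightarrow \pi_1^\dagger(S)\rightarrow 1 \]
is exact for a smooth projective family $X\rightarrow S$. As they explain, this ought to be the end of a long exact sequence, but it is not evident what the preceding terms should be. The purpose of this article is to supply those terms, and to compute them for affine varieties.

The definition we use follows the pattern of To\"en's schematic homotopy theory \cite{Toe06,KPT09}. The regular representation of the fundamental group is an ind-isocrystal, which plays the part of the functions on a universal cover. Its rigid cohomology is computed by a commutative differential graded algebra, and the higher homotopy groups are read off from a minimal model. Crystalline homotopy types of this kind were studied by Olsson \cite{Ols07}, and unipotent rigid ones by Lazda \cite{Laz14}. The construction applies to any Tannakian category of isocrystals which is closed under subquotients and extensions. We write $\pi_n^\dagger$ for the groups obtained from all overconvergent isocrystals, and $\pi_n^F$ for those obtained from isocrystals whose irreducible constituents admit Frobenius structures.

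\begin{theoremu}[\ref{theo: les}] Let $f:X\rightarrow S$ be a smooth projective morphism of smooth varieties over a perfect field of characteristic $p$, whose base and fibres are geometrically connected. Let $x$ be a rational point of $X$, and $s=f(x)$. For $\star\in\{\dagger,F\}$ there is a long exact sequence
\[ \cdots\rightarrow \pi_2^{\star,f}(X_s)\rightarrow \pi_2^\star(X)\rightarrow \pi_2^\star(S)\rightarrow \pi_1^{\star,f}(X_s)\rightarrow \pi_1^\star(X)\rightarrow \pi_1^\star(S)\rightarrow 1. \]
\end{theoremu}

The groups $\pi_n^{\star,f}(X_s)$ are built from the isocrystals on the fibre whose constituents occur in restrictions from $X$. Some such modification is forced: we give a family of curves for which the kernel of $\pi_1^\dagger(X_s)\rightarrow\pi_1^\dagger(X)$ is not commutative, and so cannot be the image of any $\pi_2$ (Proposition \ref{prop: example}). The theorem is the $p$-adic counterpart of a result of Pridham \cite[Theorem 3.32]{Pri11}. Its proof combines the theorem of Lazda and P\'al with Qin's recent proof of Berthelot's conjecture \cite{Qin26}.

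Our main result computes these groups in the affine case.

\begin{theoremu}[\ref{theo: main}] Let $X$ be a smooth, geometrically connected affine variety over a perfect field of characteristic $p$, with a rational point $x$. For every overconvergent isocrystal $E$ on $X$ whose constituents admit Frobenius structures, the natural maps
\[ H^i(\pi_1^F(X,x),E_x)\rightarrow H^i_\rig(X/K,E) \]
are isomorphisms. Equivalently, $\pi_n^F(X,x)=0$ for all $n\geq 2$.
\end{theoremu}

Thus the rigid cohomology of a smooth affine variety, in every degree, is determined by its tensor category of isocrystals. Nothing of the sort is true for connections in characteristic $0$, as an affine quadric surface shows. One consequence is that over an affine base the $F$-version of the sequence above breaks up, and the sequence of fundamental groups is exact on the left.

The model for this result is Achinger's theorem that affine schemes in characteristic $p$ are $K(\pi,1)$ for the \'etale topology \cite{Ach17}. Our statement is not a formal consequence of his. He kills torsion classes on finite \'etale covers, whereas pull-back to such a cover is injective on rigid cohomology. We do follow his geometric strategy, which is to reduce to affine space and then to fibre it by a generic family of parallel parabolas. Achinger shows that higher direct images along this fibration are locally constant, using Saito's characteristic cycle and the Deligne--Laumon theorem. A $p$-adic version of the latter, in terms of arithmetic $\ca{D}$-modules, is due to Lazda \cite{Laz18}.

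We prove the corresponding statement for isocrystals directly, from the theory of differential equations on annuli. There are two ideas. The first is that the radii of convergence of an isocrystal along a generic parabola do not change when the parabola is translated. This comes from a counting argument, which shows that solutions converge in every direction at least as far as they do in a generic one. The second is that, modulo $p^N$, a differential operator on an annulus is a matrix of finite size. Its invertibility is therefore an open condition, and can be tested on fibres. Together these give a finiteness theorem for relative de\thinspace Rham cohomology over the whole base, after which the theorem follows by induction on the dimension.

In the last section we draw some consequences, and also settle a question about the component group of $\pi_1^\dagger$.

\begin{theoremu}[\ref{theo: pi0}] Let $X$ be a connected, geometrically unibranch variety over an algebraically closed field of characteristic $p$. Every overconvergent isocrystal on $X$ with finite monodromy becomes trivial on a finite \'etale cover. Hence $\pi_0(\pi_1^\dagger(X))\cong\pi_1^\et(X)$.
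\end{theoremu}

This was known in the presence of Frobenius structures \cite{Cre92}, for smooth projective $X$ \cite{LP17}, and for proper $X$ \cite{LZ26}. The general question is raised in \cite[Remark 7.26]{Pal22} and left open in \cite[Remark 3.3]{LZ26}.

We do not prove that $\pi_n^\dagger(X)$ vanishes for affine $X$. Without Frobenius structures, Liouville exponents can make the relative cohomology infinite dimensional, and our argument does not apply. The preprint \cite{Qin26} is used only to define the higher homotopy groups and to construct the long exact sequence. The cohomological form of Theorem \ref{theo: main} is independent of it.

\subsection*{Notations and conventions}

\begin{itemize}
\item Throughout, $k$ is a perfect field of characteristic $p>0$. It is the residue field of a complete discrete valuation ring $\ca{V}$, with uniformiser $\varpi$ and fraction field $K$ of characteristic $0$. A variety is a separated $k$-scheme of finite type. Whenever $k$ is replaced by a finite extension, $K$ is replaced by the corresponding unramified one.
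\item When Frobenius structures appear, we fix an automorphism $\sigma$ of $\ca{V}$ lifting the $q$-power map, for some power $q$ of $p$. A Frobenius structure is one for some power of $(q,\sigma)$.
\item $\Isoc^\dagger(X)$ is the category of overconvergent isocrystals on $X/K$, and $\mathbf{1}$ is its unit object. We abbreviate $H^i_\rig(X/K,E)$ to $H^i(X,E)$.
\item For an affine group scheme $G$ over $K$, $\Rep(G)$ is the category of all representations, not necessarily finite dimensional, and $\ca{O}_G$ is the left regular representation.
\item The Berkovich spectrum of an affinoid algebra $A$ is $\ca{M}(A)$, and $\ca{H}(x)$ is the completed residue field at a point $x$. Radii of closed discs and annuli lie in $|\overline{K}^\times|$. We set $\omega=|p|^{1/(p-1)}$.
\end{itemize}

\section{Homotopy groups of a category of isocrystals}\label{sec: def}

Call a full subcategory of $\Isoc^\dagger(X)$ \emph{thick} if it contains $\mathbf{1}$ and is closed under tensor products, duals, subquotients and extensions. Let $\Isoc^F(X)$ consist of the objects whose irreducible constituents admit Frobenius structures.

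Any $E$ with a Frobenius structure lies in $\Isoc^F(X)$. Indeed, Frobenius pull-back is exact and preserves the length of $E$, so it permutes the isomorphism classes of the constituents of $E$. It follows that $\Isoc^F(X)$ is thick, and is preserved by pull-back and by finite \'etale push-forward.

We take the following two facts from \cite[\S1.3, Theorems 4.1.24 and 6.1.1]{Qin26}. In them $\Perf(X)$ denotes the category of perfect complexes on the arithmetic de\thinspace Rham stack of $X/K$.
\begin{enumerate}
\item[(Q1)] $\Perf(X)$ is a $K$-linear stable symmetric monoidal $\infty$-category, contravariant in $X$. It has a $t$-structure whose heart is the tensor category $\Isoc^\dagger(X)$, and $\mathrm{Hom}(\mathbf{1},E[i])=H^i(X,E)$.
\item[(Q2)] If $f$ is smooth and proper, then $f^*$ has a right adjoint $f_*$, which takes isocrystals to bounded complexes and commutes with base change.
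\end{enumerate}
The base change assertion holds because, for smooth $f$, the functor $f_*$ is a shift of $f_!$ in Qin's formalism.

Suppose now that $X$ is geometrically connected, that $x\in X(k)$, and that $\ca{C}\subset\Isoc^\dagger(X)$ is thick. Let $G=\pi_1^{\ca{C}}(X,x)$ be the Tannaka dual of $\ca{C}$. Passing to ind-objects gives an exact tensor functor $\Rep(G)\rightarrow\mathrm{Ind}(\Perf(X))$. On the target we have the lax symmetric monoidal functor $\Gamma_X=\mathbf{R}\mathrm{Hom}(\mathbf{1},-)$, which preserves colimits. Hence
\[ A^{\ca{C}}(X):=\Gamma_X(\ca{O}_G) \]
is an $E_\infty$-algebra over $K$, or equivalently a commutative differential graded algebra. It is augmented by restricting to $x$ and evaluating at $1\in G$. Its $H^0$ is $K$. Its $H^1$ is zero, since $\ca{C}$ is closed under extensions and $\ca{O}_G$ is injective.

Let $A$ be any augmented algebra with $H^{<0}(A)=0$ and $H^0(A)=K$. Write $\pi^n(A)$ for the space of generators of degree $n$ of its minimal Sullivan model \cite[\S14]{FHT01}. This is the $n$th cohomology group of the cotangent complex of $A$ at the augmentation. So if $A'\rightarrow A\rightarrow A''$ are such algebras, with $A''\cong A\otimes^{\mathbf{L}}_{A'}K$, there is a long exact sequence
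\begin{equation}\label{eq: cot} 0\rightarrow\pi^1(A')\rightarrow\pi^1(A)\rightarrow\pi^1(A'')\rightarrow\pi^2(A')\rightarrow\pi^2(A)\rightarrow\cdots. \end{equation}

\begin{definition} For $n\geq2$, the homotopy group $\pi_n^{\ca{C}}(X,x)$ is the commutative unipotent group scheme $\mathrm{Spec}\,\mathrm{Sym}\,\pi^n(A^{\ca{C}}(X))$. For $\ca{C}=\Isoc^\star(X)$ we denote it by $\pi_n^\star(X,x)$.
\end{definition}

Group cohomology is a universal $\delta$-functor, so there are natural maps $H^i(G,E_x)\rightarrow H^i(X,E)$ for $E\in\ca{C}$. We say that a class in $H^i(X,E)$ is \emph{effaceable} if it is killed by some injection $E\hookrightarrow E'$ in $\ca{C}$. A class of degree $1$ is always effaceable, by the extension that it defines \cite[Proposition 1.3.1]{CLS99}.

\begin{lemma}\label{lemma: equiv} The following are equivalent.
\begin{enumerate}
\item $\pi_n^{\ca{C}}(X,x)=0$ for all $n\geq2$.
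\item $H^i(X,\ca{O}_G)=0$ for all $i>0$.
\item $H^i(G,E_x)\rightarrow H^i(X,E)$ is an isomorphism for all $i$ and all $E\in\ca{C}$.
\item Every class of positive degree with coefficients in $\ca{C}$ is effaceable.
\item Every class of positive degree in $H^*(X,E)$, for $E\in\ca{C}$, dies in $H^*(X,E\otimes E')$ for some injection $\mathbf{1}\hookrightarrow E'$ in $\ca{C}$.
\end{enumerate}
\end{lemma}

\begin{proof} Both (1) and (2) say that the minimal model is $K$. Injective representations are summands of direct sums of copies of $\ca{O}_G$, so (2) is equivalent to (3). Since $E\otimes\ca{O}_G\cong\ca{O}_G^{\oplus\rk E}$, (2) implies (5), which implies (4). Finally, assume (4). A class in $H^i(X,\ca{O}_G)$ comes from a finite dimensional $E\subset\ca{O}_G$, where it is killed by some $E\hookrightarrow E'$. The inclusion $E\subset \ca{O}_G$ extends to $E'$ by injectivity, and this gives (2).
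\end{proof}

\section{The long exact sequence of a smooth projective morphism}\label{sec: les}

Let $f:X\rightarrow S$ be a smooth projective morphism of smooth varieties, whose base and fibres are geometrically connected. Fix $x\in X(k)$ and $\star\in\{\dagger,F\}$, and put $s=f(x)$. Let $\ca{C}_s\subset\Isoc^\dagger(X_s)$ consist of the objects each of whose constituents occurs in $E|_{X_s}$ for some $E\in\Isoc^\star(X)$. This is a thick subcategory, and we write $\pi_n^{\star,f}(X_s,x)$ for its homotopy groups.

\begin{theorem}\label{theo: les} There is a long exact sequence of affine group schemes
\begin{multline*} \cdots\rightarrow\pi_{n+1}^\star(S,s)\rightarrow\pi_n^{\star,f}(X_s,x)\rightarrow\pi_n^\star(X,x)\rightarrow\pi_n^\star(S,s)\rightarrow\cdots\\ \cdots\rightarrow\pi_2^\star(S,s)\rightarrow\pi_1^{\star,f}(X_s,x)\rightarrow\pi_1^\star(X,x)\rightarrow\pi_1^\star(S,s)\rightarrow1. \end{multline*}
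\end{theorem}

Write $H$, $G_X$ and $G_S$ for the three fundamental groups, and $A(X_s)$, $A(X)$ and $A(S)$ for the three algebras. If $E\in\Isoc^\star(X)$, the cohomology objects of $f_*E$ lie in $\Isoc^\star(S)$. For $\star=F$ this is because a Frobenius structure on $E$ induces one on each of them: by (Q2), bijectivity can be checked on the rigid cohomology of the fibres.

The sequence $H\rightarrow G_X\rightarrow G_S\rightarrow1$ is exact. For $\star=\dagger$ this is \cite[Theorem 7.3]{LP17}, as $H$ is a quotient of $\pi_1^\dagger(X_s,x)$. For $\star=F$, passing to quotients shows that $G_X\rightarrow G_S$ is surjective and that the image of $H$ is normal. Moreover, an object of $\Isoc^F(X)$ which is trivial on $X_s$ is pulled back from its push-forward in degree $0$, which lies in $\Isoc^F(S)$.

Let $N=\ker(G_X\rightarrow G_S)$ and $U=\ker(H\rightarrow N)$. By the definition of $\ca{C}_s$, the group $U$ acts trivially on every irreducible representation of $H$, so it is unipotent. We will compare all three algebras with
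\[ A_N:=\Gamma_{X_s}(\ca{O}_N). \]
Note that $H^0(A_N)=K$, because $H\rightarrow N$ is surjective.

\begin{lemma}\label{lemma: em1} The natural map $A(X)\otimes^{\mathbf{L}}_{A(S)}K\rightarrow A_N$ is a quasi-isomorphism.
\end{lemma}

\begin{proof} For every $\ca{O}_{G_S}$-module $M$ in $\Rep(G_X)$, restriction to the fibre gives a natural map
\[ \mu_M:\Gamma_X(M)\otimes^{\mathbf{L}}_{A(S)}K\rightarrow\Gamma_{X_s}(M\otimes_{\ca{O}_{G_S}}K). \]
The lemma concerns $M=\ca{O}_{G_X}$. First take $M=E\otimes\ca{O}_{G_S}$ with $E\in\Isoc^\star(X)$. By the projection formula and (Q2), $\mu_M$ is the map
\[ \Gamma_S(P\otimes\ca{O}_{G_S})\otimes^{\mathbf{L}}_{A(S)}K\rightarrow s^*P \]
for $P=f_*E$. Both sides are exact in $P$, so to see that this is a quasi-isomorphism we may assume that $P\in\Isoc^\star(S)$. Then $P\otimes\ca{O}_{G_S}\cong\ca{O}_{G_S}^{\oplus\rk P}$ as an $\ca{O}_{G_S}$-module in $\Rep(G_S)$, and the claim is clear. Taking colimits, $\mu_M$ is a quasi-isomorphism for $M=E\otimes\ca{O}_{G_S}$ with any $E\in\Rep(G_X)$.

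It remains to show that $\ca{O}_{G_X}$ is a summand of such a module. Since $G_S=G_X/N$, the functor $M\mapsto M\otimes_{\ca{O}_{G_S}}K$ is an equivalence onto $\Rep(N)$. So we need $\ca{O}_N$ to be a summand of a representation restricted from $G_X$. The restriction of $\ca{O}_{G_X}$ to $N$ is injective, because $G_X/N$ is affine. It contains every irreducible representation of $N$, because $N$ is normal \cite[Theorem A.1]{EHS08}. As $\ca{O}_N$ is a direct sum of injective hulls of irreducible representations, it is a summand of a direct sum of copies of $\ca{O}_{G_X}$.
\end{proof}

Write $H$ as the limit of its algebraic quotients $H_\alpha$, and let $U_\alpha\subset H_\alpha$ be the image of $U$. Let $\fr{u}^\vee$ be the colimit of the duals $\fr{u}_\alpha^\vee$ of their Lie algebras. The Chevalley--Eilenberg algebra $\bigwedge\fr{u}^\vee$ is a minimal Sullivan algebra generated in degree $1$.

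\begin{lemma}\label{lemma: em2} There is a map of algebras $\bigwedge\fr{u}^\vee\rightarrow A_N$ such that $A_N\otimes^{\mathbf{L}}_{\bigwedge\fr{u}^\vee}K\cong A(X_s)$.
\end{lemma}

\begin{proof} Let $\Omega_\alpha$ be the relative de\thinspace Rham complex of $H_\alpha\rightarrow H_\alpha/U_\alpha$. It is a bounded commutative differential graded algebra in $\Rep(H)$. Since $U_\alpha$ is unipotent, it is a resolution of $\ca{O}_{H_\alpha/U_\alpha}$. The left invariant forms make up the subalgebra $\bigwedge\fr{u}_\alpha^\vee$, and $\Omega_\alpha=\ca{O}_{H_\alpha}\otimes\bigwedge\fr{u}_\alpha^\vee$.

Filter $\ca{O}_{H_\alpha}$ by its socle filtration for right translation by $U_\alpha$. This gives an exhaustive, $H$-stable filtration of $\Omega_\alpha$ whose graded pieces are free differential graded modules over $\bigwedge\fr{u}_\alpha^\vee$. Hence $\Omega_\alpha\otimes^{\mathbf{L}}_{\bigwedge\fr{u}_\alpha^\vee}K\cong\ca{O}_{H_\alpha}$. Now apply $\Gamma_{X_s}$, which preserves colimits, and take the colimit over $\alpha$.
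\end{proof}

\begin{proof}[Proof of Theorem \ref{theo: les}] By Lemma \ref{lemma: em2} and \eqref{eq: cot}, we have $\pi^1(A_N)=\fr{u}^\vee$ and $\pi^n(A_N)=\pi^n(A(X_s))$ for $n\geq2$. Lemma \ref{lemma: em1} and \eqref{eq: cot} then give an exact sequence
\[ 0\rightarrow\fr{u}^\vee\overset{\tau}{\rightarrow}\pi^2(A(S))\rightarrow\pi^2(A(X))\rightarrow\pi^2(A(X_s))\rightarrow\pi^3(A(S))\rightarrow\cdots. \]
We wish to dualise this and splice it with $1\rightarrow U\rightarrow H\rightarrow G_X\rightarrow G_S\rightarrow1$. For that it suffices to show that $U$ is commutative, since then $U=\mathrm{Spec}\,\mathrm{Sym}\,\fr{u}^\vee$ as a group.

Let $\bigwedge W$ be the minimal model of $A(S)$, so that $W^1=0$. Let $\bigwedge W\otimes\bigwedge V$ be a relative minimal model of $A(X)$ \cite[Theorem 14.12]{FHT01}. Then $\bigwedge V$ is the minimal model of $A_N$, and $\bigwedge V^1\cong\bigwedge\fr{u}^\vee$. For $v\in V^1$ we have $dv=\tau(v)+\delta(v)$, where $\tau(v)\in W^2$ and $\delta:V^1\rightarrow\bigwedge^2V^1\subset V^1\otimes V^1$ is dual to the Lie bracket. The component of $d^2v=0$ in $W^2\otimes V^1$ reads $(\tau\otimes1)\delta(v)=0$. As $\tau$ is injective, $\delta=0$.
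\end{proof}

\section{Differential modules on annuli}\label{sec: annuli}

We now begin the proof that affine varieties have no higher homotopy. In this section and the next three, $s$ is the co-ordinate on an annulus and $\theta=s\,d/ds$.

For an affinoid algebra $A$ and an interval $I\subset(0,1)$, let $A\tate{I}$ be the ring of Laurent series over $A$ which converge for $|s|\in I$. A differential module over $A\tate{I}$ is a finite free module $M$ with an $A$-linear connection; when $A$ is a field we also allow direct summands of these. We write $M(J)$ for the sections over a subinterval $J$, and $M_x$ for the fibre at $x\in\ca{M}(A)$.

Let $L$ be a complete extension of $K$, and $L_\rho$ the completion of $L(s)$ for the $\rho$-Gauss norm. A differential module of rank $n$ over $L_\rho$ has $n$ subsidiary radii of convergence, all at most $\rho$. We simply call them its radii. For a module $M$ over $L\tate{I}$, the radii at $\rho$ are those of $M\otimes L_\rho$. We will use the following results, which are largely due to Christol, Dwork, Mebkhout and Robba. All references are to \cite{Ked10}.

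\begin{enumerate}
\item[(D1)] A module $V$ over $L_\rho$ is uniquely a direct sum of modules $V_r$ having all radii equal to $r$. On each non-zero subquotient of $V_r$ the spectral radius of $d/ds$ is $\omega/r$ (Theorem 10.6.2).
\item[(D2)] For $r\leq\rho$, the number of radii which are at least $r$ is the dimension of the space of horizontal sections on a generic open disc of radius $r$ (Theorem 11.9.2).
\item[(D3)] The radii of $V$ do not change on tensoring with a rank one module whose radius exceeds all of them (Lemma 9.4.6).
\item[(D4)] Let $I$ be open. Suppose that the product of the $i$ smallest radii of $M$ has the form $C\rho^\alpha$ on $I$, and that these radii are everywhere strictly smaller than the others. Then $M$ has a direct sum decomposition separating them from the others (Theorem 12.4.2).
\item[(D5)] Suppose that $M$ is defined for $\epsilon<|s|<1$ and has a Frobenius structure. After increasing $\epsilon$ we have $M=\bigoplus_{\beta\geq0}M_\beta$, where all radii of $M_\beta$ at $\rho$ equal $\rho^{1+\beta}$. The summand $M_0$ becomes unipotent after pull-back by $s\mapsto s^e$, for some $e$ prime to $p$ (Theorems 17.2.1 and 12.6.4, Corollary 13.6.2).
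\end{enumerate}

The decompositions in (D1) and (D5) are preserved by any further derivation $\partial$ of the module which commutes with $d/ds$. Indeed, the commutator of $\partial$ with one of the projectors is a horizontal linear map exchanging its kernel and image, and is therefore zero.

\begin{definition} Let $I$ be open, and $M$ a differential module over $L\tate{I}$.
\begin{enumerate}
\item $M$ is \emph{regular} if it is a direct summand of a module with a basis on which $\theta$ acts by a constant matrix with eigenvalues in $\frac1e\Z$, for some $e$ prime to $p$.
\item $M$ is \emph{wild} if it is a direct sum of modules $M_\beta$ with $\beta>0$, where all radii of $M_\beta$ at $\rho$ equal $\rho^{1+\beta}$. The numbers $\beta$ which occur are its \emph{slopes}.
\end{enumerate}
\end{definition}

The summand $M_0$ in (D5) is regular, being a summand of the push-forward of a unipotent module along $s\mapsto s^e$.

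\begin{lemma}\label{lemma: acyclic} If $W$ is wild, then $\theta$ is bijective on $W(J)$ for every closed interval $J\subset I$.
\end{lemma}

\begin{proof} Given $w\in W(I)$, form the extension of the trivial module by $W$ in which a lift $v$ of $1$ satisfies $\theta v=w$. Its radii are those of $W$ together with $\rho$, so it splits by (D4). Hence $\theta$ is surjective on $W(I)$.

The same argument with (D1) shows that $\theta$ is surjective on each $W\otimes L_\rho$, where it is also injective. By the open mapping theorem its inverse there is bounded. Applying this at the two ends of $J$, we see that $\theta$ is bounded below on $W(J)$. Its image is therefore closed, and it contains the dense subspace $W(I)$.
\end{proof}

The next lemma is what allows us to pass between a family and its fibres.

\begin{lemma}\label{lemma: open} Let $A$ be a reduced affinoid algebra over $L$, $J$ a closed interval, and $M$ a differential module over $A\tate{J}$. Let $T=P(\theta)$ for some polynomial $P\in A[z]$.
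\begin{enumerate}
\item The set of $x\in\ca{M}(A)$ such that $T$ is bijective on $M_x$ is open.
\item If this set is all of $\ca{M}(A)$, then $T$ is bijective on $M(J')$ for every closed $J'\subset J$.
\end{enumerate}
\end{lemma}

\begin{proof} Give $A$ the supremum norm. A basis $e_i$ of $M$ then defines Gauss norms $|\cdot|_\rho$ on $M$ and on each $M_x$, and we use their maximum over $\rho\in J$. Let $R_N\subset A\tate{J}$ be the ring of series in $s^{p^N}$. Over $R_N$, the elements $s^je_i$ with $0\leq j<p^N$ are an orthogonal basis of $M$. Let $T_N$ be the $R_N$-linear operator which agrees with $T$ on this basis. Since
\[ P(\theta)\circ s^{p^Nl}=s^{p^Nl}\circ P(\theta+p^Nl)\qquad(l\in\Z), \]
there is a constant $C$ such that $\|T-T_N\|\leq C|p|^N$ for all $N$. This holds for each norm $|\cdot|_\rho$, both on $M$ and on every $M_x$.

Now $T_N$ is a finite matrix. Let $\nu_N(x)$ be the norm of its inverse on $M_x$, or $\infty$ if there is no inverse. The zero locus of $\det T_N$ in $\ca{M}(R_N)$ is compact, so $\nu_N$ is finite on an open set. On that set, Cramer's rule expresses $\nu_N$ as a maximum of finitely many weighted ratios of Gauss norms at the ends of $J$. So $\nu_N$ is continuous there.

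By the geometric series, $T$ is bijective on $M_x$ if and only if $\nu_N(x)\,C|p|^N<1$ for some $N$, and the norm of its inverse is then $\nu_N(x)$. This proves (1), and shows that the norm of the inverse is locally bounded.

In case (2), this norm is at most some $C'$ on the compact space $\ca{M}(A)$. Choose $N$ with $CC'|p|^N<1$. Then $\nu_N\leq C'$ everywhere. So $\det T_N$ is a unit in $R_N$, and $T_N^{-1}$ has norm at most $C'$ for each $|\cdot|_\rho$. The geometric series now inverts $T$ on $M(J')$.
\end{proof}

\section{Contracting homotopies in families}\label{sec: homotopy}

Fix an open interval $I$ whose closure lies in $(0,1)$, and a number $\beta_0>0$. We first find one operator which distinguishes regular modules from wild ones. An operator is called topologically nilpotent if its powers tend to $0$ in norm.

\begin{lemma}\label{lemma: poly} There is a polynomial $u\in\Q[z]$ with $u(0)=0$ such that the following hold, for every complete extension $L/K$ and every closed $J\subset I$.
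\begin{enumerate}
\item If $N$ is regular over $L\tate{I}$, then $u(\theta)$ is topologically nilpotent on $N(J)$.
\item If $W$ is wild over $L\tate{I}$ with slopes at least $\beta_0$, then $u(\theta)$ is invertible on $W(J)$, with topologically nilpotent inverse.
\end{enumerate}
In particular, $1-u(\theta)$ is bijective on $N(J)\oplus W(J)$.
\end{lemma}

\begin{proof} We take $u=p\psi$, where $\psi(z)=\binom{z}{p^h}$ and $h$ is large.

For (1) we may assume that $\theta$ acts on a basis by a constant matrix $\Theta$ with eigenvalues in $\Z_p$. It then acts on the coefficient of $s^j$ by $j+\Theta$. Since $|\psi|\leq1$ on $\Z_p$, the Taylor coefficients of any fixed order of $\psi^n$ are bounded on $\Z_p$, uniformly in $n$. So $\psi(\theta)$ is power bounded, which proves (1).

For (2), suppose that $z$ has distance $\delta>|p|^h$ from $\Z_p$. Choose an integer $0\leq j_0<p^h$ with $|z-j_0|=\delta$. Then $|z-j|\geq|j_0-j|$ for every integer $j$, and therefore $|\psi(z)|\geq\delta/|p|^h$. It follows that, for $|\zeta|\leq|p|^{-1}$ in any complete extension of $L$, every root $z$ of $u-\zeta$ lies within $|p|^{h-2}$ of $\Z_p$.

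For such $z$ the binomial series $(1+y)^{z}$ converges for $|y|<\kappa_h$, where $\kappa_h<1$ depends only on $h$ and tends to $1$. So the rank one module defined by $\theta-z$ has radius at least $\kappa_h\rho$. Choose $h$ with $\kappa_h>\rho^{\beta_0}$ for all $\rho\in I$. By (D3) the twist of $W$ by this module is still wild, and $\theta-z$ is bijective by Lemma \ref{lemma: acyclic}. Hence $u(\theta)-\zeta$ is bijective.

Now apply Lemma \ref{lemma: open} over the disc $|\zeta|\leq|p|^{-1}$. It shows that $u(\theta)-\zeta$ has a bounded inverse on $W(J)\widehat{\otimes}L\tate{p\zeta}$. This inverse is $\sum_{n\geq0}\zeta^nu(\theta)^{-n-1}$, so $\|u(\theta)^{-n}\|=O(|p|^n)$.
\end{proof}

\begin{lemma}\label{lemma: regular} Let $N$ be regular over $L\tate{I}$, and $I'\subset I$ open. The generalised kernel $Z$ of $\theta$ on $N(I')$ is independent of $I'$, and has a closed complement on which $\theta$ is bijective. Both the projector $P$ onto $Z$ and the operator $\theta^{-1}(1-P)$ are pointwise limits of polynomials in $\theta$ with rational coefficients.
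\end{lemma}

\begin{proof} Again we may assume that $\theta$ acts by a constant matrix. A section is then a convergent sum of components in the generalised eigenspaces for the eigenvalues $j/e$, $j\in\Z$. Since $I'$ is open, these components decay exponentially in $|j|$, in each Gauss norm. Let $r$ bound the order of nilpotence. The norm of $\theta^{-1}$ on the $j$th eigenspace is $O(|j|^r)$, where $|j|$ is the real absolute value. This proves the first assertion.

For the second, put
\[ Q_l(z)=R_l(z)\binom{ez-1}{l}^r\binom{ez+l}{l}^r, \]
where $R_l$ is the polynomial of degree at most $r$ for which $Q_l\equiv1\bmod z^{r+1}$. The Taylor coefficient of order $i$ of $\binom{y}{l}$ at an integer has $p$-adic norm at most $l^i$. So the Taylor coefficients of order at most $r$ of $Q_l$ at points of $\frac1e\Z$ are $O(l^C)$, for some $C$. Thus $Q_l(\theta)$ is the identity for $j=0$, is zero for $0<|j|\leq l$, and has norm $O(l^C)$ for $|j|>l$. By the exponential decay, $Q_l(\theta)\rightarrow P$ pointwise. In the same way the polynomials $(1-Q_l)/z$, evaluated at $\theta$, tend to $\theta^{-1}(1-P)$.
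\end{proof}

Limits of this kind are used by Kedlaya to spread out horizontal sections \cite[\S3.4]{Ked07}. We use them to spread out a homotopy.

\begin{definition} Let $J$ be a closed interval with interior $J^\circ$, and $M$ a differential module over $A\tate{J}$. A \emph{contraction} of $M$ over $J$ is a family of continuous $A$-linear maps
\[ P:M(I')\rightarrow M(J^\circ),\qquad H:M(I')\rightarrow M(I'), \]
indexed by the open intervals $I'\subset J$. These are required to commute with $\theta$, to be compatible with restriction, and to satisfy $1=P+\theta H$ on $M(I')$.
\end{definition}

By taking completed tensor products, a contraction induces one after base change along any map $A\rightarrow A'$ of affinoid algebras.

\begin{proposition}\label{prop: contract} Let $A$ be a reduced affinoid algebra over $K$ whose supremum norm is multiplicative, and $\eta\in\ca{M}(A)$ the corresponding point. Let $M$ be a differential module over $A\tate{I}$, and $J\subset I$ a closed interval. Assume that:
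\begin{enumerate}
\item $M_\eta=N\oplus W$, with $N$ regular and $W$ wild with slopes at least $\beta_0$;
\item $1-u(\theta)$ is bijective on $M_x(J)$ for every $x\in\ca{M}(A)$.
\end{enumerate}
Then $M$ has a contraction over $J$.
\end{proposition}

\begin{proof} On $M_\eta$ define $P$ and $H$ as follows. On $N$ they are the two operators of Lemma \ref{lemma: regular}. On $W$ we put $P=0$ and $H=\theta^{-1}$. Since $A\rightarrow\ca{H}(\eta)$ is an isometry, $M(I')$ is the closed subspace of $M_\eta(I')$ consisting of the sections whose Laurent coefficients lie in $A$. It is enough to show that $P$ and $H$ preserve this subspace.

Let $J'\subset J$ be closed, and put $w=(1-u(\theta))^{-1}$ on $M_\eta(J')$. By Lemma \ref{lemma: open}, $w$ preserves $M(J')$. By Lemma \ref{lemma: poly}, $w-1$ is topologically nilpotent on $N(J')$, and $w$ is topologically nilpotent on $W(J')$. So $w^{p^n}$ converges to the projector $\Pi$ onto $N$, which therefore preserves $M(J')$. On $W(J')$ we have
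\[ \theta^{-1}=-\frac{u(\theta)}{\theta}\sum_{n\geq1}w^n, \]
and $u(\theta)/\theta$ is a polynomial in $\theta$. So $H(1-\Pi)$ also preserves $M(J')$. Letting $J'$ vary, $\Pi$ and $H(1-\Pi)$ preserve $M(I')$. Finally, $P$ and $H\Pi$ are pointwise limits of operators $Q(\theta)\Pi$ with $Q\in\Q[z]$, by Lemma \ref{lemma: regular}. So they too preserve $M(I')$.
\end{proof}

\section{Radii of convergence along parabolas}\label{sec: parabola}

Let $E$ be an overconvergent isocrystal with a Frobenius structure on $\A^{1+m}_k$, with co-ordinates $t$ and $y=(y_1,\ldots,y_m)$. Finite projective modules over $K\tate{t,y}^\dagger$ are free \cite[\S6]{Ked04}. So $E$ is given by a free module with integrable connection on a closed polydisc of radius $\Lambda>1$. Introduce $m$-tuples of variables $a,b,c$, and let $M$ be the pull-back of $E$ along
\[ \A^{1+3m}\rightarrow\A^{1+m},\qquad(t,a,b,c)\mapsto(t,\,at^2+bt+c). \]
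Put $s=1/t$. We regard $M$ as a family of differential modules in $s$, with parameters $a,b,c$.

Let $L$ be the completion of $K(a,b)$ for the Gauss norm. Setting $c=0$ gives a module $M^0$ over $L\tate{(\epsilon,1)}$, for any $\epsilon<1$ with $\epsilon^{-2}\leq\Lambda$. It has a Frobenius structure, so after increasing $\epsilon$ we have $M^0=\bigoplus_\beta M_\beta$ as in (D5). This decomposition is preserved by the derivations $\partial_{b_j}$.

\begin{lemma}\label{lemma: direction} For $\epsilon<\rho<1$, the spectral radius of $\partial_{b_j}$ on $M_\beta\otimes L_\rho$ is at most $\omega\rho^{-\beta}$.
\end{lemma}

Differentiating in a generic direction is a device that we learnt from the work of Kedlaya and Xiao \cite{KX10}. We give a direct proof of the estimate that we need.

\begin{proof} Put $v=s^2y$, and let $F$ be the completion of $K(s,v)$ for the Gauss norm with $|s|=\rho$ and $|v_j|=1$. Then $E$ gives an $F$-vector space $V$ with commuting derivations $\partial_s,\partial_{v_1},\ldots,\partial_{v_m}$. When $c=0$ we have $v=a+bs$. This identifies $L_\rho$ with the Gauss completion of $F(b)$, and $M^0\otimes L_\rho$ with $V\otimes_FL_\rho$. Differentiation along the parabola becomes $\partial_s+\sum_jb_j\partial_{v_j}$.

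Take independent copies $b^{(1)}=b,b^{(2)},\ldots,b^{(n)}$ of $b$. Let $V'$ be the base change of $V$ to the Gauss completion of $F(b^{(1)},\ldots,b^{(n)})$, and put
\[ D_l=\partial_s+\sum_jb^{(l)}_j\partial_{v_j}. \]
In the co-ordinates $s$ and $v-b^{(l)}s$ this derivation is $d/ds$, so (D1) applies to it. Let $r=\rho^{1+\beta}$, and let $\Pi_l$ be the projector onto the part of $V'$ where the radii for $D_l$ are at least $r$. By symmetry its rank $d$ is independent of $l$.

Each $\Pi_l$ commutes with $\partial_s$ and with the $\partial_{v_j}$, since these commute with $D_l$. It therefore commutes with every $D_{l'}$, and hence with every $\Pi_{l'}$. So $V'=\bigoplus_\Sigma V'_\Sigma$, where $\Sigma$ runs over the subsets of $\{1,\ldots,n\}$, and $\Pi_l$ acts on $V'_\Sigma$ by $1$ for $l\in\Sigma$ and by $0$ otherwise.

Suppose that $V'_\Sigma\neq0$ and $|\Sigma|>m$. Any $m+1$ of the vectors $(1,b^{(l)})$ have determinant of norm $1$. So $\partial_s$ and the $\partial_{v_j}$ are linear combinations of the commuting operators $D_l$, $l\in\Sigma$, with constant coefficients of norm at most $1$. They therefore have spectral radius at most $\omega/r$ on $V'_\Sigma$. The same is then true of every $D_l$, so $\Sigma=\{1,\ldots,n\}$.

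Let $d_0$ be the dimension of $V'_{\{1,\ldots,n\}}$. Every other non-zero piece lies in the image of at most $m$ of the projectors, so
\[ n(d-d_0)\leq m\rk E. \]
For large $n$ this forces $d=d_0$. Hence $\partial_{v_j}$ has spectral radius at most $\omega/r$ on the image of $\Pi_1$, and in particular on $M_\beta\otimes L_\rho$.

Finally, $\partial_{b_j}=s\partial_{v_j}+\partial'_j$, where $\partial'_j$ differentiates in $b_j$ with $v$ held fixed. The latter acts on $V\otimes_FL_\rho$ through the second factor, so has spectral radius $\omega$. The two terms commute, and the first has spectral radius at most $\rho\omega/r=\omega\rho^{-\beta}$ on $M_\beta\otimes L_\rho$.
\end{proof}

\begin{proposition}\label{prop: translate} Let $1\leq\lambda<1/\epsilon$. Let $x$ be a point of the Berkovich polydisc $|a|,|b|\leq1$, $|c|\leq\lambda$ which lies over the Gauss point of the polydisc $|a|,|b|\leq1$. Then on the annulus $\epsilon<|s|<1/\lambda$ we have $M_x=N\oplus W$, where $N$ is regular, and $W$ is wild with the same positive slopes as $M^0$.
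\end{proposition}

\begin{proof} The field $\ca{H}(x)$ contains $L$, and we have $|cs|<1$ on the annulus. The operators $\partial_b^\nu/\nu!$ have norm at most $1$ on $L$. So the substitution $b\mapsto b+cs$ defines a homomorphism
\[ \iota:g\mapsto\sum_\nu\frac{(cs)^\nu}{\nu!}\,\partial_b^\nu g \]
from functions on the annulus over $L$ to functions on the annulus over $\ca{H}(x)$. Since
\[ at^2+bt+c=at^2+(b+cs)t, \]
we have $M_x=\iota^*M^0$, with $d/ds$ acting on $M^0$ by $\partial_s+\sum_jc_j\partial_{b_j}$. Thus $M_x=\bigoplus_\beta\iota^*M_\beta$.

By Lemma \ref{lemma: direction}, at radius $\rho$ the Taylor isomorphism $\sum_\nu\delta^\nu\partial_b^\nu/\nu!$ of $M_\beta$ converges for $|\delta|<\rho^\beta$. When $\beta=0$ we may put $\delta=cs$. This gives a horizontal isomorphism between $\iota^*M_0$ and the constant base change of $M_0$ to $\ca{H}(x)$, which is regular.

Now let $\beta>0$. Choose a generic point $s_0$ of radius $\rho$ in an extension of $\ca{H}(x)$, and put $b_0=b+cs_0$. The point $(s_0,a,b_0)$ induces the Gauss norm on $K(s,a,b)$. Expanding around it, with $a$ held fixed, we realise $M_\beta$ on the polydisc of pairs $(s,b')$ with $|s-s_0|<\rho$ and $|b'-b_0|<1$. Consider the two lines
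\[ b'=b_0,\qquad b'=b_0+c(s-s_0). \]
Restricting to the first gives $M_\beta$ on a generic disc. Restricting to the second gives $\iota^*M_\beta$ on a generic disc. The Taylor isomorphism identifies the two for $|s-s_0|<\min(\rho,\rho^\beta/\lambda)$. Since $\rho<1/\lambda$, this bound is strictly larger than $\rho^{1+\beta}$. By (D2), all radii of $\iota^*M_\beta$ at $\rho$ equal $\rho^{1+\beta}$.
\end{proof}

\section{Push-forward along a quadratic projection}\label{sec: push}

Let $D_R$ be the open disc $|t|<R$. Let $B_\lambda$ be the closed polydisc $|c|\leq\lambda$, with ring of functions $A_\lambda$. For a free module with integrable connection $M$ on $D_R\times B_\lambda$, write $G^0_{R,\lambda}$ and $G^1_{R,\lambda}$ for the kernel and cokernel of $\partial_t$ on its global sections. These are $A_\lambda$-modules with integrable connection. The proof of the next result is a version of Kiehl's finiteness argument \cite{Kie67}.

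\begin{proposition}\label{prop: finite} Let $1<R_-<R_+$. Suppose that $M$ is defined for $|t|\leq R_+$ and $|c|\leq\lambda$, and has a contraction over the annulus $R_-\leq|t|\leq R_+$. Then for $R_-<R<R_+$ the modules $G^0_{R,\lambda}$ and $G^1_{R,\lambda}$ are finitely generated and independent of $R$. Moreover $G^1_{R,\lambda}\otimes A_{\lambda'}\cong G^1_{R,\lambda'}$ for $\lambda'\leq\lambda$.
\end{proposition}

\begin{proof} Write $M_R$ for the sections on $D_R\times B_\lambda$, and fix $R<R'<R_+$. Recall that $\theta=-t\partial_t$.

Suppose that $g\in M_R$ and $\partial_tg\in M_{R'}$. The identity $g=Pg+H\theta g$ shows that $g$ extends to the annulus $R_-<|t|<R'$, so $g\in M_{R'}$. Hence restriction from $R'$ to $R$ is bijective on $G^0$ and injective on $G^1$.

Next take any $g\in M_R$. Applying the contraction to $tg$, we can write $g=\partial_th+z$ on $R_-<|t|<R$, where $z$ extends to $R_-<|t|<R_+$. Split $h=h_++h_-$ into non-negative and negative powers of $t$. Then $h_+\in M_R$, and $h_-$ converges for all $|t|>R_-$. So $g-\partial_th_+=\partial_th_-+z$ lies in $M_{R'}$. This proves independence of $R$.

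The module $G^0_{R,\lambda}$ embeds into $M|_{t=0}$, so is finitely generated. For $G^1$, let $\overline{M}$ be the Banach $A_\lambda$-module of sections over a closed disc with radius strictly between $R$ and $R'$. After rescaling, the monomials $t^je_i$ form an orthonormal basis of $\overline{M}$ for an equivalent norm, and they tend to $0$ in $M_R$. We have just seen that
\[ M_{R'}\oplus M_R\rightarrow M_R,\qquad(g,h)\mapsto g+\partial_th \]
is a surjection of Fr\'echet spaces. By the open mapping theorem, null sequences lift along it to null sequences. We obtain an $A_\lambda$-linear map $\kappa:\overline{M}\rightarrow M_{R'}\subset\overline{M}$ which takes the basis to a null sequence, and satisfies $g-\kappa g\in\partial_tM_R$ for all $g$. Such a $\kappa$ is the sum of an operator of finite rank and one of norm less than $1$. So the cokernel of $1-\kappa$ is finitely generated, and it surjects onto $G^1_{R,\lambda}$.

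The same argument applies over $B_{\lambda'}$. So $G^1_{R,\lambda}\otimes A_{\lambda'}\rightarrow G^1_{R,\lambda'}$ is a horizontal map of coherent modules with integrable connection. At $c=0$ both fibres are the cokernel of $\partial_t$ on $D_R\times\{0\}$. The map is therefore an isomorphism.
\end{proof}

We can now prove the analogue for isocrystals of Achinger's Bertini theorem.

\begin{theorem}\label{theo: bertini} Let $E\in\Isoc^F(\A^{1+m}_k)$ be realised on the polydisc of radius $\Lambda>1$. After a finite extension of $k$, there exist $a,b\in\ca{V}^m$ and $1<R\leq\Lambda^{1/2}$ with the following property. In the co-ordinates $t$ and $c=y-at^2-bt$, the kernel $G^0(E)$ and the cokernel $G^1(E)$ of $\partial_t$ on
\[ \underset{\lambda\rightarrow1^+}{\mathrm{colim}}\;\Gamma(D_R\times B_\lambda,E) \]
are objects of $\Isoc^F(\A^m_k)$.
\end{theorem}

\begin{proof} We are free to decrease $\Lambda$. So we may assume that a composition series of $E$ is defined on the polydisc, with free graded pieces. Overconvergent connections are closed under subquotients and extensions among coherent modules with integrable connection (\cite[Proposition 2.2.7]{Ber96}, \cite[Proposition 1.2.2]{CLS99}). By the snake lemma we may therefore replace $E$ by the sum of its constituents. After replacing $q$ by a power, $E$ then has a $q$-power Frobenius structure.

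Let $M$ and $\epsilon$ be as in \S\ref{sec: parabola}. Let $\Phi$ be the $\sigma$-linear Frobenius lift which raises each of $t,a,b,c$ to the $q$th power. Choose $R_1>1$ such that $R_1^q<1/\epsilon$, and such that the isomorphism $\Phi^*M\cong M$ is defined on the polydisc of radius $R_1$. Then choose radii
\[ 1<\lambda^q<R_-<R<R^q<R_+<R_1^q. \]
Let $J=[1/R_+,1/R_-]$, and let $I\supset J$ be an open interval whose closure lies in $(\epsilon,\lambda^{-q})$. Let $\beta_0>0$ be a lower bound for the positive slopes of $M^0$, and $u$ the polynomial of Lemma \ref{lemma: poly}.

Consider the set of points $x$ of the polydisc $|a|,|b|\leq1$, $|c|\leq\lambda^q$ at which $1-u(\theta)$ is not bijective on $M_x(J)$. It is compact by Lemma \ref{lemma: open}. By Proposition \ref{prop: translate} and Lemma \ref{lemma: poly}, its image in $\ca{M}(K\tate{a,b})$ does not contain the Gauss point. But the Gauss point is the filtered intersection of the compact sets $T_g=\{|g|=1\}$, as $g$ runs over the polynomials in $\ca{V}[a,b]$ with non-zero reduction. So the image is disjoint from some $T_g$.

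The supremum norm on $T_g\times B_{\lambda^q}$ is multiplicative, and the corresponding point lies over the Gauss point. Propositions \ref{prop: translate} and \ref{prop: contract} now give a contraction of $M$ over $J$, with parameters in $T_g\times B_{\lambda^q}$. After extending $k$, choose a rational point at which the reduction of $g$ does not vanish, and specialise $(a,b)$ to its Teichm\"uller lift. Then $M$ becomes $E$, written in the co-ordinates $(t,c)$. The contraction specialises, and so does the isomorphism $\Phi^*M\cong M$, because $\sigma(a)=a^q$ and $\sigma(b)=b^q$.

By Proposition \ref{prop: finite}, $G^1(E)=G^1_{R,\lambda}\otimes K\tate{c}^\dagger$ is a coherent module with integrable connection. Pull-back of relative forms along $\Phi:D_R\times B_\lambda\rightarrow D_{R^q}\times B_{\lambda^q}$ gives a horizontal map
\[ \Phi^*G^1_{R,\lambda^q}\cong\Phi^*G^1_{R^q,\lambda^q}\rightarrow G^1_{R,\lambda} \]
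between modules of the same rank. At $c=0$ it is pull-back on de\thinspace Rham cohomology along $t\mapsto t^q$, which is injective by the existence of the trace map. So it is an isomorphism. Thus $G^1(E)$ has a Frobenius structure, and is overconvergent by \cite[Th\'eor\`eme 2.5.7]{Ber96}. Finally, $G^0(E)$ is a horizontal submodule of $E|_{t=0}$, so also lies in $\Isoc^F(\A^m_k)$.
\end{proof}

\section{Asphericity of affine varieties}\label{sec: affine}

In this section effaceability always refers to the category $\Isoc^F$. We call a smooth variety \emph{aspherical} if every class of positive degree with coefficients in $\Isoc^F$ is effaceable. This definition needs no base point.

\begin{lemma}\label{lemma: cover} Let $g:Y\rightarrow X$ be a finite \'etale surjection of smooth varieties.
\begin{enumerate}
\item A class $\xi\in H^i(X,E)$ is effaceable if $g^*\xi$ is.
\item If $X$ is aspherical, then so is $Y$.
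\end{enumerate}
\end{lemma}

\begin{proof} The functor $g_*$ is exact, and $H^i(X,g_*E')=H^i(Y,E')$. If $g^*E\hookrightarrow E'$ kills $g^*\xi$, then $E\hookrightarrow g_*E'$ kills $\xi$. This proves (1).

For (2), let $\xi\in H^i(Y,E)$ correspond to $\xi'\in H^i(X,g_*E)$. Then $\xi$ is the image of $g^*\xi'$ under $g^*g_*E\rightarrow E$. Choose $g_*E\hookrightarrow E'$ killing $\xi'$. The push-out of $g^*g_*E\hookrightarrow g^*E'$ along $g^*g_*E\rightarrow E$ is an injection which kills $\xi$.
\end{proof}

\begin{proposition}\label{prop: space} Affine space $\A^n_k$ is aspherical.
\end{proposition}

\begin{proof} We use induction on $n$, for all $k$ at once. The case $n=0$ is clear, so let $n=1+m$ and $\xi\in H^i(\A^n_k,E)$. We may assume that $i\geq2$. Represent $\xi$ by a closed form on a polydisc of radius $\Lambda>1$, and apply Theorem \ref{theo: bertini}. The extension of $k$ that this requires is harmless by Lemma \ref{lemma: cover}(1). Let $\mathrm{pr}:\A^n_k\rightarrow\A^m_k$ be the projection to $c$.

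Let $C(E)$ be the colimit over $\lambda$ of the de\thinspace Rham complexes of $E$ on $D_R\times B_\lambda$. It maps to the complex which computes $H^*(\A^n_k,E)$, and $\xi$ lifts to a class $\tilde\xi\in H^i(C(E))$. Separating the forms which involve $dt$ gives an exact sequence
\[ H^i(\A^m_k,G^0(E))\rightarrow H^i(C(E))\rightarrow H^{i-1}(\A^m_k,G^1(E)). \]
For $E'\in\Isoc^F(\A^m_k)$ we have $G^j(E\otimes\mathrm{pr}^*E')=G^j(E)\otimes E'$. So there is a similar sequence for $E\otimes\mathrm{pr}^*E'$, which is natural in $E'$.

Since $i-1\geq1$, the inductive hypothesis and Lemma \ref{lemma: equiv} give $\mathbf{1}\hookrightarrow E'$ such that the image of $\tilde\xi$ dies in $H^{i-1}(\A^m_k,G^1(E)\otimes E')$. So after tensoring with $\mathrm{pr}^*E'$, the class $\tilde\xi$ comes from $H^i(\A^m_k,G^0(E)\otimes E')$. In the same way we find $\mathbf{1}\hookrightarrow E''$ which kills this last class. Then $E\hookrightarrow E\otimes\mathrm{pr}^*(E'\otimes E'')$ kills $\tilde\xi$, and hence $\xi$.
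\end{proof}

\begin{theorem}\label{theo: main} Every smooth affine $k$-variety $X$ is aspherical. If $X$ is geometrically connected and $x\in X(k)$, then
\[ H^i(\pi_1^F(X,x),E_x)\cong H^i_\rig(X/K,E) \]
for all $i$ and all $E\in\Isoc^F(X)$, and $\pi_n^F(X,x)=0$ for all $n\geq2$.
\end{theorem}

\begin{proof} We may assume that $X$ is connected. Choose a closed immersion $X\subset\A^n_k$. Since $X$ is affine, its tangent bundle has a complement $\ca{N}$ in $X\times\A^n_k$. The addition map from the total space of $\ca{N}$ to $\A^n_k$ is \'etale along the zero section. Choose a function on $\ca{N}$ which is $1$ on the zero section and vanishes wherever the map is not \'etale. Let $Y\subset\ca{N}$ be the open set where this function is invertible.

Then $Y$ is affine and \'etale over $\A^n_k$. By \cite[Proposition 5.2.1]{Ach17}, any such scheme admits a \emph{finite} \'etale map to $\A^n_k$. So $Y$ is aspherical, by Proposition \ref{prop: space} and Lemma \ref{lemma: cover}(2). But $X$ is a retract of $Y$. To efface a class on $X$, we therefore pull it back to $Y$, efface it there, and restrict to the zero section. The remaining assertions follow from Lemma \ref{lemma: equiv}.
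\end{proof}

\section{Applications and complements}\label{sec: app}

We begin with some direct consequences of Theorem \ref{theo: main}.

\begin{corollary} Let $X$ be smooth, affine and geometrically connected, and let $x\in X(k)$.
\begin{enumerate}
\item The group $\pi_1^F(X,x)$ has cohomological dimension at most $\dim X$, and its finite dimensional representations have finite dimensional cohomology.
\item The group $\pi_1^F(\A^n_k,0)$ has cohomological dimension exactly $n$. In particular it determines $n$.
\item For $E\in\Isoc^F(X)$, the maps $H^i(\pi_1^\dagger(X,x),E_x)\rightarrow H^i_\rig(X/K,E)$ are surjective.
\end{enumerate}
\end{corollary}

\begin{proof} Rigid cohomology on $X$ is computed by a de\thinspace Rham complex of length $\dim X$, and is finite dimensional on $\Isoc^F(X)$ by \cite{Ked06}. This gives (1). For (2), note that $\G_m^n$ is a finite \'etale cover of $\A^n_k$, and has non-zero cohomology in degree $n$. For (3), the isomorphism of Theorem \ref{theo: main} factors through the given map.
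\end{proof}

Combining Theorems \ref{theo: les} and \ref{theo: main} gives the following.

\begin{corollary} In the situation of Theorem \ref{theo: les}, assume that $S$ is affine. Then
\[ 1\rightarrow\pi_1^{F,f}(X_s,x)\rightarrow\pi_1^F(X,x)\rightarrow\pi_1^F(S,s)\rightarrow1 \]
is exact, and $\pi_n^{F,f}(X_s,x)\cong\pi_n^F(X,x)$ for all $n\geq2$.
\end{corollary}

For the rest of the article $k$ is algebraically closed, and isocrystals need not have Frobenius structures.

\begin{theorem}\label{theo: pi0} Let $X$ be a connected, geometrically unibranch $k$-variety, and $x\in X(k)$. Every $E\in\Isoc^\dagger(X)$ with finite monodromy group becomes trivial on a finite \'etale cover of $X$. Consequently $\pi_0(\pi_1^\dagger(X,x))\cong\pi_1^\et(X,x)$.
\end{theorem}

\begin{proof} The second statement follows from the first by Galois descent. Langer and Zhang have shown that if $E$ is trivialised by a dominant morphism, then it is trivialised by a finite \'etale cover \cite[Corollary 3.4]{LZ26}. So it suffices to find such a dominant morphism. Finiteness of monodromy does not depend on the base point, so we may assume that $X$ is smooth and affine. We may also replace $K$ by a finite extension, and so assume that the monodromy group $\Delta$ is constant.

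The regular representation of $\Delta$ is a commutative algebra $\ca{A}$ in $\Isoc^\dagger(X)$, with $\ca{A}_x=K^\Delta$. Since $E$ embeds in a sum of copies of $\ca{A}$, it is enough to trivialise $\ca{A}$. Let $\mathrm{Spf}(A)$ be a smooth formal lift of $X$. The realisation of $\ca{A}$ on it is a Galois algebra over $A[1/p]$ with group $\Delta$. Let $B$ be the integral closure of $A$ in this algebra; it is finite over $A$.

On the residue polydisc $]x[$, the Taylor isomorphism identifies $\ca{A}$ with the constant algebra $K^\Delta$. This gives $|\Delta|$ distinct homomorphisms $B\rightarrow\ca{O}(]x[)$. Their images consist of functions which are integral over $A$, and hence bounded by $1$. The ring of all functions on $]x[$ bounded by $1$ is the completed local ring $\widehat{A}_x$. We thus have a finite map
\[ B\otimes_A\widehat{A}_x\rightarrow\prod_{\Delta}\widehat{A}_x, \]
which is an isomorphism after inverting $p$. Its source is normal, because $A$ is excellent. So it is an isomorphism, and $B$ is \'etale over $A$ at $x$. After shrinking $X$, we may assume that $Y=\mathrm{Spec}(B/\varpi)$ is finite \'etale over $X$.

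The algebra $B\otimes_AB[1/p]$ is split, so $\ca{A}|_Y$ is split as a convergent isocrystal. It remains to see that its idempotents are overconvergent. Approximate one of them by an overconvergent section $e_0$. Then $|e_0^2-e_0|<1$ on a strict neighbourhood, where the iteration $e_{n+1}=3e_n^2-2e_n^3$ converges to an idempotent extending the given one. Idempotents are horizontal, so $\ca{A}|_Y$ is trivial in $\Isoc^\dagger(Y)$.
\end{proof}

Finally, we show that the group $\pi_1^{\dagger,f}(X_s,x)$ in Theorem \ref{theo: les} cannot be replaced by $\pi_1^\dagger(X_s,x)$, whatever commutative group one takes for $\pi_2(S)$.

\begin{proposition}\label{prop: example} Let $p$ be odd and $K=W(k)[1/p]$. There is a smooth projective family $X\rightarrow S$ of curves of genus $2$ such that the kernel of $\pi_1^\dagger(X_s,x)\rightarrow\pi_1^\dagger(X,x)$ is not commutative.
\end{proposition}

\begin{proof} Let $\mu\in k\setminus\{0,1\}$, and let $S=\A^1_k\setminus\{0,1,\mu\}$ with co-ordinate $\lambda$. Consider the smooth projective families
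\[ X:\;y^2=(z^2-1)(z^2-\mu)(z^2-\lambda),\qquad Y:\;y^2=(z-1)(z-\mu)(z-\lambda), \]
and the evident double cover $g:X\rightarrow Y$. Choose $\mu$ such that $Y$ has a supersingular fibre. Choose $s$ with $Y_s$ ordinary, and let $x$ lie on the section $(z,y)=(1,0)$ of $X$. Take a character $\chi:\pi_1^\et(Y_s)\rightarrow\Z_p^\times$ of infinite order. Let $\ca{L}$ be the isocrystal on $X_s$ underlying the unit root $F$-isocrystal attached to $g^*\chi$ \cite{Cre87}.

We claim that the kernel acts on $\ca{L}_x$ through all of $\G_m$. If not, some positive power of $\ca{L}$ is a character of the image $N$ of $\pi_1^\dagger(X_s,x)$. As $N$ is normal, this character has a non-zero eigenspace in some finite dimensional representation of $\pi_1^\dagger(X,x)$. The stabiliser of that eigenspace has finite index and contains $N$. By \cite[Theorem 7.3]{LP17} and Theorem \ref{theo: pi0}, it corresponds to a finite \'etale cover $S'\rightarrow S$. The determinant of the eigenspace is then a rank one isocrystal $\ca{L}'$ on $X_{S'}$ which extends $\ca{L}^{\otimes n}$, for some $n>0$.

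Twisting by an isocrystal from $S'$, we may assume that $\ca{L}'$ is trivial along the section. The quotient of its Frobenius pull-back by $\ca{L}'$ is trivial on $X_s$, so comes from $S'$. It is also trivial along the section, and hence is trivial. Thus $\ca{L}'$ has a Frobenius structure, which we scale so that it extends the unit root structure on $\ca{L}^{\otimes n}$. It follows that $g^*\chi^n$ extends to a character of $\pi_1^\et(X_{S'})$.

Take the logarithm of this character, and then its trace along $g$. We obtain a class in $H^1_\et(Y_{S'},\Q_p)$ which is non-zero on $Y_s$. But any such class vanishes on a supersingular fibre, and so comes from $S'$ by the \'etale homotopy sequence. This contradiction proves the claim.

The cohomology of $\ca{L}$ on $X_s$ has Euler characteristic $-2$, so there is a non-split extension of $\mathbf{1}$ by $\ca{L}$. Its monodromy group is $\G_a\rtimes\G_m$. The image of the kernel in this group is a normal subgroup which surjects onto $\G_m$. It is therefore the whole group, which is not commutative.
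\end{proof}

\end{document}
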